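\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{question}[thm]{Question}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\len}{len}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathsf{m}}
\newcommand{\eps}{\epsilon}

\title{The stable commutator length of a generic mapping class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finitely generated acylindrically hyperbolic group, such as the mapping class group of a closed hyperbolic surface. Fix an arbitrary finite generating set, with exponential growth rate $\delta$. We prove that almost all elements of $[G,G]$ in the ball of radius $n$ have stable commutator length $(1+o(1))\,\delta n/(6\log n)$. Calegari and Walker proved this for a free group with a free basis and conjectured it for hyperbolic groups. The proof uses no automatic structure.

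\noindent{\bf MSC classes:} 20F65, 20F67, 20P05, 57K20, 57M07
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group with a finite symmetric generating set $S$. We write $|g|$ for word length, $B(n)$ and $\partial B(n)$ for the ball and the sphere of radius $n$, and
\[
\delta=\lim_{n\to\infty}\tfrac1n\log\#B(n).
\]
The commutator length $\operatorname{cl}(g)$ is the least number of commutators with product $g$. The \emph{stable commutator length} is $\scl(g)=\lim_k\operatorname{cl}(g^k)/k$, taken along the powers that lie in $[G,G]$. It is infinite if there are no such powers. We determine its typical value.

\begin{theorem}[Random rigidity]\label{thm:main}
Let $G$ be a finitely generated acylindrically hyperbolic group and let $S$ be any finite symmetric generating set. For each $\eps>0$ there is $K>0$ such that, for all $n\ge2$,
\[
\frac{\#\Big\{g\in B(n):\ \scl(g)<\infty,\ \Big|\scl(g)\dfrac{\log n}{n}-\dfrac{\delta}{6}\Big|>\eps\Big\}}{\#\big(B(n)\cap[G,G]\big)}\le Ke^{-\sqrt n}.
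\]
\end{theorem}

Thus the group and the generating set enter the answer only through $\delta$. If the abelianization is finite, then $\scl$ is finite everywhere and no conditioning is needed.

\begin{cor}\label{cor:mod}
Let $G$ be the mapping class group $\Mod(\Sigma)$ of a closed orientable surface of genus at least $2$, or $\Out(F_r)$ with $r\ge3$. For every finite symmetric generating set and a uniformly random $g\in B(n)$,
\[
\scl(g)\,\frac{\log n}{n}\longrightarrow\frac{\delta}{6}\qquad\text{in probability.}
\]
\end{cor}

For $G=\Mod(\Sigma)$, this gives the least genus, per unit of degree, of the base of a $\Sigma$-bundle bounded by the mapping torus of a power of $g$.

\begin{cor}[{cf.\ \cite[Appendix]{CW}}]\label{cor:hyp}
The same limit holds for a uniformly random element of $B(n)\cap[G,G]$ in any non-elementary hyperbolic group, with any finite symmetric generating set.
\end{cor}

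\subsection{History and related problems}

Farb conjectured that pseudo-Anosov elements are generic in the balls of $\Mod(\Sigma)$ \cite{Farb}. Choi proved this, with an exponential rate and linear translation length, for generating sets that consist mostly of a Schottky set \cite{Choi1}. He later proved genericity for all generating sets and in all acylindrically hyperbolic groups \cite{Choi2,Choi3}. Ding and Yang obtained the exponential rate in that generality \cite{DY}. These results give the type of a typical element and its translation length up to a constant factor.

Stable commutator length is a less accessible invariant. By Bavard duality it is a supremum over all homogeneous quasimorphisms, which form an infinite-dimensional space in these groups \cite{BF}. Bestvina, Bromberg and Fujiwara decided which mapping classes have positive $\scl$ \cite{BBFscl}. Calegari and Maher showed that $\scl$ is of order $n/\log n$ for random geodesics in hyperbolic groups and for random walks on $\Mod(\Sigma)$ \cite{CM}. Their upper and lower constants do not match.

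The closest earlier work is that of Calegari and Walker \cite{CW}. They found the constant $\log(2r-1)/6$ for the free group of rank $r$ with a free basis, and they conjectured the constant $\delta/6$ for hyperbolic groups. Corollary \ref{cor:hyp} is this conjecture, with elements sampled from balls. For balls in $\Mod(\Sigma)$, we know of no earlier determination even of the order of magnitude.

Two questions are left open.

\begin{question}
Does $\operatorname{cl}(g)\log n/n$ also converge in probability?
\end{question}

\begin{question}
Does a typical closed Teichm\"uller geodesic of length $T$ in genus $h$ have stable commutator length $(1+o(1))(h-1)T/\log T$?
\end{question}

\subsection{Strategy for Theorem \ref{thm:main}}

We first recall where the constant comes from in a free group \cite{CW}. Cut a random word $g$ of length $n$ into \emph{legs} of length $m$. If $e^{2\delta m}$ is slightly less than $n$, then all pairs of consecutive legs occur in $g$, about equally often. Three pairs $(a^{-1},b)$, $(b^{-1},c)$, $(c^{-1},a)$ fit together around a \emph{tripod}. The tripods assemble into a trivalent ribbon graph whose boundary covers $g$. Per sheet, it has $n/2m$ edges and Euler characteristic $-n/6m$. Hence $\scl(g)$ is at most about $n/12m\approx\delta n/(6\log n)$. A ribbon graph with longer edges would contain many \emph{combs}, that is, boundary arcs together with their neighbouring edges. These force more coincidences than a random word has.

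We borrow the tripods and the combs. The difficulty is that an arbitrary word metric provides neither letters that cancel exactly nor independence between consecutive legs.

For letters we use the standard path of $g$ in a projection complex. These paths form tripods up to a bounded number of edges. In Section \ref{sec:stat} we show that their statistics concentrate, at all scales up to $\log n$. The reason is that two different rates for one statistic could be spliced together at any position. The position could be read off from the result, and the ball would have too many elements.

In \cite{Choi1} the generating set is designed so that the ball resembles a random walk. In Section \ref{sec:upper} we obtain such a resemblance for every generating set, by choosing the cuts instead. We cut the standard path at random, at certain finite patterns found by a density argument. Consecutive legs then look like two steps of a symmetric random walk, which is what the tripods require. In Section \ref{sec:lower} we show that a more efficient surface would compress the description of $g$.

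\section{Standard paths}\label{sec:paths}

\emph{Until Section \ref{sec:proof}, $G$ is a finitely generated acylindrically hyperbolic group with no nontrivial finite normal subgroup.} The letter $C$, and the constants in $O(\cdot)$, depend only on $G$, $S$ and the choices made in this section, unless a subscript says otherwise. Note that $\delta>0$. We put $w(g)=e^{-\delta|g|}$ and call $\sum_{g\in A}w(g)$ the \emph{weight} of a set $A$.

Fix a non-elementary acylindrical action on a hyperbolic space. There is a loxodromic element $f$ whose maximal virtually cyclic overgroup is $\langle f\rangle$ \cite[Theorem 6.14]{DGO}, \cite[Lemma 5.6]{Hull}. The projection complex of the translates of its axis \cite{BBF,BBFS} has vertex set $G/\langle f\rangle$ and base vertex $o=\langle f\rangle$.

We use the modified projection distances $d_Y(X,Z)$ of \cite{BBFS} and a large threshold $\Theta$. The \emph{standard path} $\gamma(X,Z)$ goes from $X$ to $Z$ through the vertices $Y$ with $d_Y(X,Z)>\Theta$, in their natural order. Edges are oriented. Two edges leaving $Y$, with endpoints $X$ and $Z$, are \emph{opposite} if $d_Y(X,Z)>\Theta$.

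\begin{fact}[{\cite[Sections 2--4]{BBFS}}]\label{fact:paths}
\begin{enumerate}
\item Translates, reverses and subpaths of standard paths are standard.
\item A path is standard if and only if, at each interior vertex, the two edges leaving that vertex along the path are opposite.
\item Each side of a triangle of standard paths consists of an initial part shared with one of the other sides, at most three further edges, and a terminal part shared with the remaining side.
\end{enumerate}
\end{fact}

Since $\langle f\rangle$ is malnormal, $G$ acts freely on oriented edges. We choose \emph{frames} $\tau(e)\in G$ such that $\tau(he)=h\tau(e)$ and $e$ leaves $\tau(e)o$.

Since $f$ translates along its axis, a large power $z$ of $f$ has the following property. For any edges $e,e'$ leaving $o$, the edge $z^je'$ is opposite to $e$ for all but at most one $j\in\Z$. In particular, $z^ie$ and $z^je$ are opposite for $i\ne j$.

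Put $\gamma(g)=\gamma(o,go)$, and let $N(g)$ be its number of edges. Fact \ref{fact:paths}(3) gives $N(g)\le C|g|$. A \emph{pattern} is a $G$-orbit of finite standard paths, and a \emph{window} is a subpath of a given path. The \emph{letter} at an interior vertex is the pattern of the two adjacent edges. By freeness, a path is determined by its first edge and its letters.

The following device is a form of the extension lemma, cf.\ \cite{Yang}. Fix $h\notin\langle f\rangle$. Given $x,y\in G$, choose $u,u'\in\{1,z\}$ such that, for
\[
x*y:=xuhu'y,
\]
the path $\gamma(x*y)$ is the concatenation of $\gamma(x)$, $xu\gamma(h)$ and $xuhu'\gamma(y)$. This is possible by Fact \ref{fact:paths}(2). Call the first edge of $xu\gamma(h)$ the \emph{junction}. It determines $xu$. Hence $x*y$ and the junction determine $(x,y)$ up to four choices, and each $g$ equals $x*y$ for at most $4N(g)$ pairs.

Fix a geodesic word for each $g$, and let $g_t$ be its prefix of length $t$. Cut the word at times $0=t_0<\dots<t_r=|g|$ into \emph{blocks} $b_j=g_{t_j}^{-1}g_{t_{j+1}}$. Fact \ref{fact:paths}(3) and induction on $r$ give the next lemma.

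\begin{lem}\label{lem:blocks}
The path $\gamma(g)$ consists of possibly empty subpaths $\beta_j\subseteq g_{t_j}\gamma(b_j)$, in the order of $j$, together with at most $3r$ further edges.
\end{lem}

We speak of \emph{$L$-blocks} when $t_j=jL$ for $j<r$ and the last block has length at most $L$. The edges of the $\beta_j$ are \emph{block edges}. For $e\in\beta_j$, the edge $g_{t_j}^{-1}e$ lies in a finite set that depends only on $L$.

We also need the anchored length estimate of Ding and Yang.

\begin{fact}[\cite{DY}]\label{fact:anchor}
For each $\eps>0$ there is $E(\eps)$ such that, whenever a geodesic word for $g$ is cut into $r$ blocks,
\[
\sum_jN(b_j)\le N(g)+\eps|g|+E(\eps)r.
\]
\end{fact}

Together with Lemma \ref{lem:blocks}, this gives
\begin{equation}\label{eq:loss}
\sum_j\big(N(b_j)-|\beta_j|\big)\le\eps|g|+(E(\eps)+3)r.
\end{equation}

Finally, let $\mathcal Q$ be the set of homogeneous quasimorphisms of defect at most $1$. For a compact surface $\mathcal S$, let $\chi^-(\mathcal S)$ be the sum of $\min(0,\chi)$ over its components.

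\begin{fact}[{\cite{Bav}, \cite[Chapter 2]{Cal}}]\label{fact:scl}
Suppose that $\scl(g)<\infty$. Then
\[
\scl(g)=\inf\frac{-\chi^-(\mathcal S)}{2\deg\mathcal S}=\frac12\sup_{\varphi\in\mathcal Q}\varphi(g).
\]
The infimum is over oriented surfaces mapped to a $K(G,1)$ whose boundary components read positive powers of $g$, with total exponent $\deg\mathcal S$. Moreover, if an oriented surface $\mathcal S$ has boundary words $h_1,\dots,h_s$, then $\sum_i\varphi(h_i)\le-\chi^-(\mathcal S)$ for all $\varphi\in\mathcal Q$.
\end{fact}

\section{Statistics in a ball}\label{sec:stat}

\begin{definition}
Let $\eps\ge0$ and $B\ge1$. A function $\Phi:G\to\mathbb R$ is \emph{$(\eps,B)$-additive} if:
\begin{enumerate}
\item $|\Phi(g)|\le|g|$;
\item $|\Phi(x*y)-\Phi(x)-\Phi(y)|\le B$;
\item $|\Phi(g)-\sum_j\Phi(b_j)|\le\eps|g|+Br$ whenever a geodesic word for $g$ is cut into $r$ blocks.
\end{enumerate}
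\end{definition}

\begin{prop}\label{prop:conc}
We have $e^{\delta n}\le\#\partial B(n)\le Ce^{\delta n}$. If $\Phi$ is $(\eps,B)$-additive, there is a number $\m(\Phi)$, depending only on $\Phi$, such that for $C\eps<\rho\le1$,
\[
\#\{g\in\partial B(n):|\Phi(g)-\m(\Phi)n|>\rho n\}\le C\exp\Big(\delta n-\frac{\rho^Cn}{CB}\Big).
\]
\end{prop}

\begin{proof}
Put
\[
Z_n(t)=\sum_{g\in\partial B(n)}w(g)e^{t\Phi(g)},\qquad P(t)=\limsup_n\tfrac1n\log Z_n(t).
\]
Then $P$ is convex, $P(0)=0$ and $|P(t)|\le|t|$. Let $Y_n(t)=Z_n(t)e^{-nP(t)}$.

\smallskip
\emph{Step 1.} We claim that, for $|t|\le\min(\delta,1/B)$,
\begin{equation}\label{eq:Y}
C^{-1}e^{-|t|\eps n}\le Y_n(t)\le Ce^{|t|\eps n}.
\end{equation}
Cutting long words into $n$-blocks gives $nP(t)\le\log Z_n(t)+|t|\eps n+1$, which is the lower bound.

For the upper bound, let $v(g)=e^{-(\delta+P(t))|g|+t\Phi(g)}$ and $T_n=\sum_{g\in B(n)}v(g)$. Since $0\le\delta+P(t)\le2\delta$, we have $v(x)v(y)\le Cv(x*y)$. The multiplicity bound for $*$ then gives
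\[
T_n^2\le C_0nT_{2n+c_0}\qquad(n\ge1),
\]
with $C_0,c_0\le C$. Let $n_j=2^j(n+c_0)-c_0$ and $A_j=T_{n_j}/(2C_0(n_j+c_0))$. Then $A_{j+1}\ge A_j^2$. Since $T_n$ grows subexponentially, we must have $A_0\le1$. Thus $T_n\le Cn$.

It follows that $Y_j\le C$ for more than half of the $j\in[0,n]$. For some $j$, both $Y_j$ and $Y_{n-j}$ are therefore at most $C$. The upper bound follows from $Y_n\le Y_jY_{n-j}e^{|t|\eps n+2}$.

Taking $\Phi=0$ gives $\#\partial B(n)\le Ce^{\delta n}$. The inequality $\#\partial B(n)\ge e^{\delta n}$ follows from submultiplicativity.

\smallskip
\emph{Step 2.} The slope $s(t)=P(t)/t$ is nondecreasing. For $t>0$ put $D(t)=s(t)-s(-t)\in[0,2]$. We claim that there are $\theta,t_1>0$, depending only on $G$ and $S$, such that for $0<t\le t_1/B$,
\begin{equation}\label{eq:D}
D(2t)\le\eps/\theta\qquad\text{or}\qquad D(t/2)\le(1-\theta)D(2t).
\end{equation}
Suppose that both fail. Put $D=D(2t)$ and $n=\lfloor1/(\theta tD)\rfloor$. Then $s$ varies by at most $\theta D$ on each of $[t/2,2t]$ and $[-2t,-t/2]$.

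Let $\ell\le n$ and $X(g)=t(\Phi(g)-\ell s(t))$. By \eqref{eq:Y},
\[
C^{-1}\le\sum_{g\in\partial B(\ell)}w(g)e^{aX(g)}\le C\qquad\text{for }a=\tfrac12,\,1,\,2,
\]
with $C$ independent of $\theta$. The cases $a=\frac12$ and $a=2$ control both tails of the sum for $a=1$. Hence the set
\[
\mathcal A_\ell^+=\{g\in\partial B(\ell):|\Phi(g)-\ell s(t)|\le C/t\}
\]
has weight at least $1/C$. So does the set $\mathcal A_\ell^-$ defined with $s(-t)$.

There are at least $ne^{\delta n}/C$ pairs $(x,y)\in\mathcal A_\ell^+\times\mathcal A_{n-\ell}^-$ with $0\le\ell\le n$. For each of them, $g=x*y$ lies in $B(n+c_0)$ and
\[
\Phi(g)=\ell D(t)+ns(-t)+O(1/t).
\]
As $D(t)\ge D/2$, the element $g$ confines $\ell$ to an interval of length $C\theta n$.

Cut $g$ into $L$-blocks with $L=\lceil1/\theta\rceil$. There are at most $C\theta n+C$ edges that are not block edges. If the junction lies in $\beta_j$, then $|jL-\ell|\le C_\theta$. So there are at most $C\theta n+C_\theta$ possible junctions in all. Counting pairs gives
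\[
n\le C\theta n+C_\theta.
\]
This is false if we choose $\theta$ small and then $t_1$ small, because $n\ge\lfloor1/(2\theta t_1)\rfloor$. The claim follows.

\smallskip
\emph{Step 3.} Iterating \eqref{eq:D} gives $D(t)\le C((tB)^{1/C}+\eps)$. Let $\m(\Phi)$ be the right derivative of $P$ at $0$, so that $s(-t)\le\m(\Phi)\le s(t)$. Choose $t=\rho^C/(CB)$ with $C$ so large that $D(t)+\eps\le\rho/2$. By \eqref{eq:Y} and Markov's inequality, each of the two tails has weight at most $Ce^{-t\rho n/2}$.
\end{proof}

We say that a property holds for \emph{typical} $g\in\partial B(n)$ if, for some $K$ and all large $n$, it fails for at most $\exp(\delta n-n/(\log n)^K)$ elements.

Let $F$ be a function on patterns of length $k$ with $|F|\le1$. Let $\Phi_F(g)$ be the sum of $F$ over the windows of length $k$ in $\gamma(g)$. By Lemma \ref{lem:blocks} and \eqref{eq:loss}, $\Phi_F/C$ is $(\eps,E(\eps)+Ck)$-additive for every $\eps>0$. Consequently, for every $\rho>0$, uniformly in $F$ and $k$,
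\begin{equation}\label{eq:window}
\#\{g\in\partial B(n):|\Phi_F(g)-\m(\Phi_F)n|>\rho n\}\le Ce^{\delta n-n/(C_\rho k)}.
\end{equation}
This applies in particular to $N$. Put $\kappa=\m(N)$.

We have $\kappa>0$. Otherwise, for any $\eta>0$ and large $n$, the elements of $B(n)$ with $N\le\eta n$ would have weight at least $n/C$. On pairs of such elements, $*$ has multiplicity at most $C\eta n$. Since $B(2n+c_0)$ has weight at most $Cn$, this would give $n^2\le C\eta n^2$.

For a pattern $\alpha$, put $\pi(\alpha)=\m(\Phi_{1_\alpha})/\kappa$. All but $(k+3)(n/L+1)$ windows of length $k$ lie inside the paths $\beta_j$ of the $L$-blocks, and these show only finitely many patterns. Hence $\pi$ is a probability measure on the patterns of each length, and $\m(\Phi_F)=\kappa\int F\,d\pi$.

These measures are consistent. They define a shift-invariant probability measure $\pi$ on the $G$-orbits of \emph{pointed lines}, that is, bi-infinite standard paths with a base vertex. It is invariant under reversal because $\partial B(n)$ is invariant under inversion.

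\begin{lem}\label{lem:regular}
Fix $F$ as above and $\eta>0$. Call the $j$-th $L$-block \emph{regular} if $|\beta_j|$ and the sum of $F$ over the windows of $\beta_j$ are within $\eta L$ of $\kappa L$ and $\m(\Phi_F)L$, respectively.
\begin{enumerate}
\item If $L$ is large, a typical $g\in\partial B(n)$ has at most $\eta n/L$ irregular blocks. At most $C\eta n$ edges of $\gamma(g)$ lie outside the regular $\beta_j$.
\item The average of $F$ over $k$ consecutive windows of a $\pi$-random line tends to $\int F\,d\pi$ in probability as $k\to\infty$.
\item For each $\eps>0$ and all large $k$, some set of at most $e^{(1+\eps)\delta k/\kappa}$ patterns of length $k$ has $\pi$-measure at least $1-\eps$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Consider the $b\in\partial B(L)$ for which $N(b)$ or $\Phi_F(b)$ deviates from its mean by more than $\eta L/2$. By \eqref{eq:window}, their weight $\zeta$ tends to $0$ as $L\to\infty$. The elements with more than $\eta n/3L$ such blocks have weight at most $(2C)^{n/L+1}\zeta^{\eta n/3L}$, which is exponentially small for large $L$. By \eqref{eq:loss} with $\eps=\eta^2/10$, at most $\eta n/3L$ blocks satisfy $N(b_j)-|\beta_j|>\eta L/2$. This proves (1).

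For (2) and (3), choose $\eta$ small, then $L$, then $k\gg L$, and let $n\to\infty$. By (1) and Markov's inequality, all but a proportion $O(\sqrt\eta)$ of the windows of length $k$ in a typical $\gamma(g)$ have the following properties:
\begin{itemize}
\item at most $\sqrt\eta k$ of their edges lie outside the regular $\beta_j$;
\item there are block edges $e$ before and $e'$ after the window, within distance $\sqrt\eta k$ of it, with at most $\sqrt\eta k/L$ irregular blocks between them.
\end{itemize}
The first property gives (2). By the second, the blocks of $e$ and $e'$ start at times that differ by at most $(1+O(\sqrt\eta))k/\kappa$. The pattern of the window is determined by an element of the ball of that radius, two edges from a finite set, and an offset. This gives (3).
\end{proof}

\section{Tripods}\label{sec:upper}

This section proves the upper bound. Distances between measures are taken in total variation norm, which is the $\ell^1$ norm on $G$ and $G\times G$. A measure $p$ on $G$ is \emph{symmetric} if $p(a)=p(a^{-1})$.

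\begin{lem}\label{lem:tripod}
Let $g=a_1\cdots a_r$ be a random factorization with finitely many outcomes. Put $\bar r=\E r$ and
\[
Q(a,b)=\frac1{\bar r}\,\E\,\#\{i\in\Z/r:(a_i,a_{i+1})=(a,b)\}.
\]
Suppose that $\|Q-p\otimes p\|\le\eps$ for a symmetric probability measure $p$. Then every $\varphi\in\mathcal Q$ satisfies
\[
\varphi(g)-\E\sum_i\varphi(a_i)\le\Big(\frac16+C\sqrt\eps\Big)\bar r.
\]
\end{lem}

\begin{proof}
We build a ribbon graph whose pieces have real multiplicities. By continuity we may take them to be rational, and then clear denominators.

An \emph{occurrence} $x$ is an outcome together with an index $i$. Its label is $a_i$, and its mass $\mu(x)$ is the probability of the outcome divided by $\bar r$. Let $\hat p$ be the marginal of $Q$, and let $M(a)=\max(\hat p(a),\hat p(a^{-1}))$.

For each ordered pair $(x,x')$ with labels $a^{-1},a$, take a rectangle with sides $x$ and $x'$, of multiplicity $\mu(x)\mu(x')/2M(a)$. The rectangle ends at which $x$ finishes and $x'$ starts then have multiplicity
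\[
U(x,x')=\mu(x)\mu(x')/M(a).
\]
Each $x$ is covered at most $\mu(x)$ times, and the uncovered mass is $O(\eps)$. Cover it by further rectangles, closing the free side of each into a loop that reads the inverse label. In all there are $\frac12+O(\eps)$ rectangles.

Put $\eta=\sqrt\eps$. Call $(a,b,c)$ \emph{good} if $M\le(1+\eta)p$ at $a$, $b$ and $c$, and if $Q\ge(1-\eta)p\otimes p$ at $(a^{-1},b)$, $(b^{-1},c)$ and $(c^{-1},a)$. Good triples have $p^{\otimes3}$-measure $1-O(\eta)$.

For each good triple, take tripods of multiplicity $\frac13(1-3\eta)p(a)p(b)p(c)$. Their three corners are places where these three pairs occur, chosen independently in proportion to mass. An end $(x,x')$ with labels $a^{-1},a$ determines the label $b$ that follows $x$ and the label $c^{-1}$ that precedes $x'$. The tripods therefore require this end with multiplicity at most
\[
(1-3\eta)\,p(a)p(b)p(c)\,\frac{\mu(x)}{Q(a^{-1},b)}\,\frac{\mu(x')}{Q(c^{-1},a)}\le\frac{\mu(x)\mu(x')}{(1+\eta)p(a)}\le U(x,x').
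\]
So we can join rectangle ends in threes to realize all of these tripods.

Join the remaining corners in any way that attaches the finish of each occurrence to the start of its successor. This is possible because the two have equal mass. The result is a ribbon graph with edges labelled by $G$. It has $\frac12+O(\eps)$ edges and $\frac13-O(\eta)$ tripod vertices. In each component there are no more tripods than edges, so $-\chi^-\le\frac16+O(\eta)$.

The boundary consists of powers of $g$, of total degree $1/\bar r$, and the added loops. The labels covered by the first family of rectangles cancel in inverse pairs. Hence the sum of $\varphi$ over the added loops is $-\sum_a\hat p(a)\varphi(a)$. Now apply Fact \ref{fact:scl}.
\end{proof}

We next find places where the two halves of a line are almost independent and almost identically distributed. Let $W$ be a standard path with $o$ in its interior and $\pi(W)>0$. Condition a $\pi$-random line to show the pattern of $W$ at its base vertex, and translate it so that it contains $W$. We regard the resulting law $\pi_W$ as a measure on pairs of rays leaving $o$.

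\begin{lem}\label{lem:marks}
For each $\eps>0$ there are standard paths $U_1,\dots,U_q$ leaving $o$, of a common length $R$ and with pairwise opposite first edges, and a probability measure $\bar\nu$ on rays, with the following property. Let $W_{ij}$ be the reverse of $U_i$ followed by $U_j$. Then $\pi(W_{ij})>0$ for $i\ne j$, and
\[
\Big\|\frac1{q(q-1)}\sum_{i\ne j}\pi_{W_{ij}}-\bar\nu\otimes\bar\nu\Big\|\le\eps.
\]
\end{lem}

\begin{proof}
Fix $L>12/\kappa$, so that most edges of a typical $\gamma(g)$ are block edges. For a standard path $\alpha$ whose first edge has frame $1$, put
\[
\nu_n(\alpha)=\frac{\#\{(g,e):g\in\partial B(n),\ e\text{ a block edge of }\gamma(g),\ \tau(e)\alpha\subseteq\gamma(g)\}}{n\,\#\partial B(n)}.
\]
Pass to a subsequence along which all these numbers converge. The limit $\nu$ is dominated by $\kappa\pi$, so no mass escapes and $\nu$ is a measure on rays. Block edges lie in finitely many orbits, so $\nu(e_0)>0$ for some edge $e_0$. We restrict $\nu$ to the rays that begin with $e_0$.

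Let $\mathcal Y_\alpha$ be the set of $y\in B(n+C)$ such that $\gamma(y)$ begins with $\alpha$. A pair $(g,e)$ counted above, with $e\in\beta_j$, gives $y=\tau(e)^{-1}g\in\mathcal Y_\alpha$. Here $|y|=n-jL+O(1)$ and $|\tau(e)|=jL+O(1)$. Thus each $y$ comes from at most $Ce^{\delta n}w(y)$ pairs. It follows that $\mathcal Y_\alpha$ has weight at least $n\nu_n(\alpha)/C$.

Take $q$ large and distinct $i,j\le q$. For $y\in\mathcal Y_\alpha$ and $y'\in\mathcal Y_\beta$, the standard path of $y^{-1}z^{j-i}y'$ contains a translate of the path $W$ formed by the reverse of $z^i\alpha$ followed by $z^j\beta$. The product and the position of this translate determine $y$ and $y'$. Therefore
\[
n^2\nu_n(\alpha)\nu_n(\beta)\le C_q\sum_{g\in B(2n+C_q)}w(g)\Phi_{1_W}(g)\le C_qn^2\big(\pi(W)+o(1)\big).
\]
Hence $\pi(W)\ge\nu(\alpha)\nu(\beta)/C_q$ for all $\alpha$ and $\beta$.

In other words, consider the law of the lines that arrive along $z^ie_0$ and leave along $z^je_0$, and translate its two rays by $z^{-i}$ and $z^{-j}$. The density of this law with respect to $\nu\otimes\nu$ is almost everywhere positive. By martingale differentiation, at $\nu\otimes\nu$-almost every $(\xi,\xi')$ the two measures become equal in total variation, as $R\to\infty$, once they are conditioned on the first $R$ edges of $\xi$ and $\xi'$.

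Choose $\xi_1,\dots,\xi_q$ independently according to $\nu$, and then take $R$ large. Let $U_i$ consist of the first $R$ edges of $z^i\xi_i$. Let $\nu_i$ be the translate of $\nu$ by $z^i$, conditioned on $U_i$. Then $\pi_{W_{ij}}$ is within $\eps/2$ of $\nu_i\otimes\nu_j$. Take $\bar\nu=\frac1q\sum_i\nu_i$. The missing diagonal terms contribute $O(1/q)$.
\end{proof}

\emph{For the rest of this section, fix a small $\eps>0$ and paths as in Lemma \ref{lem:marks}.} A \emph{mark} on a standard path is a triple $(h,i,j)$, with $h\in G$ and $i\ne j$, such that $hW_{ij}$ is a window of the path. It is centred at $ho$ and has mass $1/(q(q-1)\pi(W_{ij}))$. On a $\pi$-random line, the expected mass of the marks centred at a given vertex is $1$. By Lemma \ref{lem:regular}(2), we can fix $R'$ such that the mass within distance $R'$ of the base vertex, divided by $2R'+1$, is within $\eps$ of $1$ in $L^1(\pi)$.

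Put
\[
k=\Big\lfloor(1-4\eps)\frac{\kappa\log n}{2\delta}\Big\rfloor.
\]
We cut a line as follows. Choose \emph{targets} on it by a stationary renewal process whose gaps are uniform on the integers in $[k,(1+\eps)k]$. For each target, choose a mark $(h,i,j)$ within distance $R'$, with probability proportional to mass, and call $h$ the \emph{cut}. If there is no such mark, let the cut be the frame of one of the two edges leaving the target, chosen at random. The \emph{legs} are the elements $c^{-1}c'$ for consecutive cuts $c,c'$. This procedure commutes with translation and with reversal.

\begin{lem}\label{lem:pairs}
Let $Q_\pi$ be the law of the two legs adjacent to a target at the base vertex of a $\pi$-random line. For large $n$, it is within $O(\eps)$ of $p\otimes p$ for some symmetric probability measure $p$.
\end{lem}

\begin{proof}
Suppose that each mark near the target were given its mass divided by $2R'+1$. By shift invariance, the line seen from the mark would then have the averaged law of Lemma \ref{lem:marks}, and the offset of the target would be independent of it. The true joint law differs from this by $O(\eps)$.

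Since $\eps k\gg R'$, measuring the two adjacent gaps from the mark instead of from the target changes the law by $o(1)$. After that change, the next leg is a random function of the forward ray. The inverse of the previous leg is an independent copy of the same random function, applied to the backward ray.

So $Q_\pi$ is within $O(\eps)$ of the law of $(a^{-1},b)$, where $a$ and $b$ are independent with a common law $p_0$. The two marginals of $Q_\pi$ are equal by stationarity. Hence $p_0$ is within $O(\eps)$ of its symmetrization $p$.
\end{proof}

\begin{prop}\label{prop:upper}
For typical $g\in\partial B(n)$, either $\scl(g)=\infty$ or
\[
\scl(g)\le(1+C\sqrt\eps)\frac{\delta n}{6\log n}.
\]
\end{prop}

\begin{proof}
Cut $\gamma(g)$ in the same way, using the targets at distance at least $k$ from its ends, and add the cuts $1$ and $g$. We get a random factorization $g=a_1\cdots a_r$. For typical $g$,
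\[
\bar r=(1+O(\eps))\frac{2\delta n}{\log n}.
\]

\smallskip
\emph{Step 1: the law of pairs.} The law of the two legs at a target depends only on a window of length $2(1+\eps)k+O_\eps(1)$ around it. By Lemma \ref{lem:regular}(3), some set of at most $n^{1-\eps}$ such patterns has $\pi$-measure at least $1-\eps$. Apply \eqref{eq:window} to the indicators of all of its $2^{n^{1-\eps}}$ or fewer subsets. For typical $g$, the empirical law of these windows is then within $O(\eps)$ of $\pi$. By Lemmas \ref{lem:pairs} and \ref{lem:tripod},
\begin{equation}\label{eq:upper}
\varphi(g)\le\E\sum_i\varphi(a_i)+\Big(\frac16+C\sqrt\eps\Big)\bar r\qquad\text{for all }\varphi\in\mathcal Q.
\end{equation}
Also, the empirical law $\hat p$ of a leg is within $O(\eps)$ of a symmetric measure.

The values $(\varphi(s))_{s\in S}$, for $\varphi\in\mathcal Q$, are bounded modulo homomorphisms, because each homologically trivial word has finite $\scl$. Homomorphisms vanish on elements of finite $\scl$. So it suffices to consider the set $\mathcal Q_0$ of those $\varphi\in\mathcal Q$ with $|\varphi|\le C$ on $S$. We will show that, for typical $g$,
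\begin{equation}\label{eq:error}
\E\sum_i\varphi(a_i)=O(\eps\bar r)\qquad\text{for all }\varphi\in\mathcal Q_0.
\end{equation}
Then \eqref{eq:upper} and Fact \ref{fact:scl} give the proposition.

Put $m=\lfloor\log n/(2\delta)\rfloor$. There is a subset $\mathcal N\subseteq\mathcal Q_0$, of cardinality at most $(Cm)^{\#B(m)}\le\exp(n^{2/3})$, such that each $\varphi\in\mathcal Q_0$ is within $1$ of some $\varphi'\in\mathcal N$ on $B(m)$. The difference $\psi=\varphi-\varphi'$ is antisymmetric, has defect at most $2$, and satisfies
\begin{equation}\label{eq:psi}
|\psi(a)|\le C(1+|a|/m)\qquad(a\in G).
\end{equation}
We prove \eqref{eq:error} separately for $\varphi'$ and for $\psi$.

\smallskip
\emph{Step 2: the term $\varphi'$.} The function $\varphi'/C$ is $(0,C)$-additive, and $\m(\varphi')=0$ by inversion. Apply Proposition \ref{prop:conc} with $\rho=(\log n)^{-2}$. For typical $g$ we get $\varphi'(g)=o(\bar r)$ for all $\varphi'\in\mathcal N$.

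Let $M=\lceil1/\eps\rceil$ and
\[
H_i=\frac1M\Big(\sum_{j=1}^M\varphi'(a_{i+j})-\varphi'(a_{i+1}\cdots a_{i+M})\Big)\in[-1,1].
\]
Group the legs into runs of length $M$ in the $M$ possible ways, and average. This gives
\[
\sum_i\varphi'(a_i)=\varphi'(g)+\sum_iH_i+O(r/M+M).
\]
The expectation of $H_i$, given the position of its first target, is a function $F$ of a window of length $O(Mk)$. Reversal changes the sign of $H_i$, so $\int F\,d\pi=0$. By \eqref{eq:window}, for typical $g$ we have $|\Phi_F(g)|\le\eps n$ for all $\varphi'\in\mathcal N$. Targets have density at most $1/k$, so $\E\sum_iH_i=O(\eps\bar r)$. Hence \eqref{eq:error} holds for $\varphi'$.

\smallskip
\emph{Step 3: the term $\psi$.} Take $L\ge(R+R'+1)/\eps$ so large that Lemma \ref{lem:regular}(1) holds with $\eta=\eps$ and $F=0$. Call a cut \emph{anchored at time $jL$} if the window of radius $R+R'+1$ around its target lies in $\beta_j$. Such a cut is within word distance $k$ of $g_{jL}$ when $n$ is large. The cuts $1$ and $g$ are anchored at times $0$ and $n$. The expected number of unanchored cuts is $O(\eps\bar r)$.

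Call a leg \emph{ordinary} if both of its cuts are anchored, at times that differ by at most $10k/\kappa$. An ordinary leg has word length at most $Ck$. If both cuts of a leg are anchored but the leg is not ordinary, then at least half of its time is spent in irregular blocks. So the expected number of non-ordinary legs is $O(\eps\bar r)$.

On $B(Ck)$ the function $\psi$ is bounded and antisymmetric, and $\hat p$ is almost symmetric. The ordinary legs therefore contribute $O(\eps\bar r)$ to $\E\sum_i\psi(a_i)$.

Multiply out each maximal run of non-ordinary legs. This changes the sum by at most $2$ per leg in the run. Each run begins and ends at anchored cuts. A run of $s$ legs spends time at most $Csk$ in regular blocks, while all irregular blocks together take time at most $\eps n$. So the products of the runs have expected total word length $O(\eps n)$. By \eqref{eq:psi}, they also contribute $O(\eps\bar r)$. This proves \eqref{eq:error}.
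\end{proof}

\section{Combs}\label{sec:lower}

This section proves the lower bound. Put
\[
\ell=\frac{\kappa\log n}{\delta}.
\]
This is the number of letters that carry as much information as one position in $\gamma(g)$.

A \emph{position} is the index of an interior vertex of $\gamma(g)$. A \emph{match} is a pair of intervals of positions, of equal length, such that the letters of one are the reverses of the letters of the other, read backwards. It assigns a partner to each position in either interval.

A \emph{gadget} is a finite set of matches, each with one of its intervals declared \emph{deleted}, that satisfies two conditions:
\begin{itemize}
\item the deleted intervals are disjoint;
\item repeatedly replacing a deleted position by its partner eventually gives a position that is not deleted.
\end{itemize}
Its \emph{saving} $\sigma$ is the number of deleted positions. We may assign it \emph{cost} $c$ if its intervals can be divided into $c+1$ or fewer groups, each of diameter at most $(\log n)^4$.

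A single match of length $s$ always yields a gadget with $\sigma\ge(s-1)/2$, even if its two intervals overlap. Indeed, we can delete those positions of the later interval that come after their partners.

\begin{lem}\label{lem:compress}
Fix $\eps>0$ and $A\ge1$. A typical $g\in\partial B(n)$ has the following property. Consider finitely many gadgets, each with at most $A$ matches and cost at most $A$, with multiplicities $\mu_i\ge0$. Suppose that $\sum_i\mu_i\le An/\log n$, and that each position belongs to gadgets of total multiplicity at most $A$. Then
\[
\sum_i\mu_i(\sigma_i-c_i\ell)\le\eps n.
\]
\end{lem}

\begin{proof}
Suppose that the inequality fails for $g$. Take a Poisson sample of the gadgets with intensities $\theta\mu_i$. Keep a deleted position only if neither it nor its partner belongs to another gadget of the sample. Each is kept with probability at least $1-2A\theta$. Let $r$ be the size of the sample, $c$ its total cost, and $\sigma$ the number of deleted positions that are kept.

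We have $\sum_i\mu_i\sigma_i\le CAn$. So for $\theta$ small in terms of $\eps$ and $A$,
\[
\E[\sigma-c\ell-\theta r\ell]\ge\theta\eps n/2.
\]
Fix a sample that attains this bound. Since $\sigma\le Cn$, it has $r=O_\theta(n/\log n)$.

We first count the possible samples, as lists of intervals, with given $r$ and $c$. One group from each gadget can be placed by choosing an unordered list of $r$ positions, in $e^{o(n)}$ ways. The other groups can be placed in $(Cn)^c$ ways. The remaining data can be chosen in $(\log n)^{O_A(r)}$ ways. The total is $e^{c\log n+o(n)}$.

The sample determines the set $\mathcal D$ of kept deleted positions. This set is a union of $O_A(r)$ intervals: the endpoints of all sampled intervals divide the positions into $O_A(r)$ pieces, and we use only pieces that belong to a single gadget. The letters outside $\mathcal D$ determine those in $\mathcal D$.

We now count the $g$ that admit a given sample. Let $\eta\ll\theta\eps$. We may assume that $g$ satisfies Lemma \ref{lem:regular}(1) for $\eta$, $F=0$ and a suitable $L$. At least $(\sigma-C\eta n-o(n))/((\kappa+\eta)L)$ regular paths $\beta_j$ lie inside $\mathcal D$.

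In each interval of $\mathcal D$ that contains at least two of them, choose an edge of the first and an edge of the last. Omit the part of the geodesic word between the starting times of these two blocks. Record the following data:
\begin{itemize}
\item the omitted time intervals;
\item the positions of the chosen edges in $\gamma(g)$, and the edges themselves relative to the points $g_{jL}$ of their blocks;
\item the group element represented by each remaining part of the word.
\end{itemize}
The first two items take $e^{o(n)}$ values. By Proposition \ref{prop:conc}, the third takes at most $\exp(\delta n-\delta\sigma/\kappa+C\eta n+o(n))$ values.

These data determine $g$. Each remaining part gives the pattern of the standard path between the chosen edges at its two ends. So all letters outside $\mathcal D$ are known, and hence all letters are known. The first part locates $\gamma(g)$ in the complex, and the last part then gives $g$.

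Summing over samples, the number of such $g$ is at most
\[
\exp\Big(\delta n-\frac\delta\kappa\cdot\frac{\theta\eps n}{2}+C\eta n+o(n)\Big),
\]
because $c\log n=\delta c\ell/\kappa$. This is exponentially smaller than $e^{\delta n}$.
\end{proof}

Next we turn a surface into a ribbon graph of matches. Let $g$ have infinite order, and let $\mathcal S$ be a surface as in Fact \ref{fact:scl}, without closed components. Divide $\partial\mathcal S$ into $\deg\mathcal S$ segments that read $g$. \emph{From here on, all counts and sums over $\mathcal S$ are divided by $\deg\mathcal S$.}

\begin{lem}\label{lem:ribbon}
There is a ribbon graph with boundary $\partial\mathcal S$ that has $E$ edges, $V_3$ vertices of valence three, $V'$ vertices of valence at most two, and no other vertices, with the following properties.
\begin{enumerate}
\item $E+V'\le-3\chi(\mathcal S)+3$.
\item Each boundary segment is identified with $\gamma(g)$, lengthened by $2$ at each end. The sides of the edges partition these segments into intervals, possibly of length zero.
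\item After removing a bounded amount from each end, the two sides of an edge $e$ form a match, possibly empty. We write $\len(e)$ for its length.
\end{enumerate}
\end{lem}

\begin{proof}
Triangulate $\mathcal S$ as a $\Delta$-complex whose vertices are the endpoints of the boundary segments. Each edge of the triangulation reads an element $x\in G$. Identify that edge with $\gamma(x)$, lengthened by $2$ at each end.

By Fact \ref{fact:paths}(3), the three lengths in each triangle satisfy the strict triangle inequalities. Foliate each triangle by arcs joining points at equal distance from a corner, so that there is one three-pronged singularity. Develop the triangle into the projection complex. By the same fact, a leaf at distance more than $3$ from the singular leaf and from the corners joins two points with the same image.

All lengths are integers, so all leaves are compact. The nonsingular leaves that meet $\partial\mathcal S$ form finitely many bands. We count the vertices of the triangulation as singular leaves. Every leaf at distance more than $3$ from the two bounding leaves of its band satisfies the condition above in each triangle it crosses. Since $\mathcal S$ is oriented, the two ends of a trimmed band form a match.

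Take the bands as edges. The cyclic order of their ends along $\partial\mathcal S$ defines a ribbon graph. Let $E_0$ be the number of bands and $V_{\ge3}$ the number of vertices of valence at least three. Then
\[
\chi(\mathcal S)=\sum_J\chi(J)-E_0,
\]
where $J$ runs over the components of the complement of the bands.

We have $\chi(J)\le0$ unless $J$ is contractible. A contractible $J$ contains no closed leaf, since all interior singularities have negative index. It is therefore either a vertex of the triangulation or a trivalent tree of singular leaves. In the second case it gives a single vertex of the ribbon graph, of valence at least three. Hence $\chi(\mathcal S)\le V_{\ge3}+1-E_0$.

Split each vertex of valence at least four into trivalent vertices by adding edges of length zero. This preserves $V_{\ge3}-E_0$, so $-\chi(\mathcal S)\ge E-V_3-1$. Since $2E\ge3V_3+V'$, item (1) follows.
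\end{proof}

\begin{prop}\label{prop:lower}
For each $\eps>0$, a typical $g\in\partial B(n)$ satisfies
\[
\scl(g)\ge(1-C\eps)\frac{\delta n}{6\log n}.
\]
\end{prop}

\begin{proof}
Elements of finite order are exponentially rare \cite{DY}, so we exclude them. Let $\mathcal S$ be as above. We may assume that $-\chi(\mathcal S)\le\delta n/\log n$, so that $E\le Cn/\log n$. For typical $g$, Lemma \ref{lem:ribbon} gives
\[
\sum_e\len(e)\ge\kappa n/2-\eps n.
\]

Fix $d=\lceil1/\eps\rceil$. We apply Lemma \ref{lem:compress}, with $A$ large in terms of $d$, to several families of gadgets. Each gadget has multiplicity $1/\deg\mathcal S$. The hypotheses of the lemma hold because the edges cover each position at most once per sheet, and each edge occurs in $O(d)$ gadgets at each position.

\smallskip
\emph{Step 1: single edges and single vertices.} Call an edge \emph{long} if $\len(e)>(\log n)^2$. Divide the long edges into matches of length between $\frac12(\log n)^2$ and $(\log n)^2$. Each gives a gadget of cost $1$ whose saving exceeds $\ell$ by at least a third of its length. So the long edges have total length $O(\eps n)$.

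Call an edge \emph{local} if its two sides are within distance $(\log n)^3$ of each other in $\gamma(g)$. Let $E_{\rm loc}$ be the number of local edges. A local edge that is not long gives a gadget of cost $0$. So the local edges have total length $O(\eps n)$.

An edge that is neither long nor local gives a gadget of cost $1$ and saving $\len(e)$. Using those with $\len(e)>\ell$, we see that the truncated lengths $\lambda(e)=\min(\len(e),\ell)$ satisfy
\begin{equation}\label{eq:total}
\sum_e\lambda(e)\ge\kappa n/2-O(\eps n).
\end{equation}

For a vertex $v$, let $\lambda(v)$ be the sum of $\lambda$ over the edge ends at $v$. Call $v$ \emph{good} if it is trivalent and has no local edge.

Suppose that a trivalent vertex has exactly one local edge and no long edge. Let $e_1,e_2$ be its other two edges. Their sides at the corner between them are adjacent intervals. Their other two sides are far from that corner and close to each other. Deleting the two adjacent sides gives a gadget of cost $1$ and saving $\len(e_1)+\len(e_2)$. Hence the sum of $(\len(e_1)+\len(e_2)-\ell)_+$ over these vertices is at most $\eps n$.

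A trivalent vertex with at least two local edges has $\lambda(v)\le\ell$, apart from the contribution of those edges. There are at most $2E_{\rm loc}$ vertices with a local edge, and only $O(n/(\log n)^2)$ with a long edge. Since $\sum_v\lambda(v)=2\sum_e\lambda(e)$, we obtain
\begin{equation}\label{eq:good}
\sum_{v\text{ good}}\lambda(v)\ge2\sum_e\lambda(e)-2\ell E_{\rm loc}-2\ell V'-O(\eps n).
\end{equation}

\smallskip
\emph{Step 2: combs.} A \emph{spine} is a sequence of $d$ consecutive sides along the boundary, belonging to edges $e_1,\dots,e_d$. If the vertex between $e_i$ and $e_{i+1}$ is good, its third edge is a \emph{tooth}. We discard the spines that cross an endpoint of a boundary segment, or that have a long edge among the $e_i$ or the teeth. There are only $O_d(n/(\log n)^2)$ of these.

For each non-local $e_i$, let $I_i$ be the interval formed by the other side of $e_i$ and the sides of teeth adjacent to it. It has length $O((\log n)^2)$ and is disjoint from the spine. Call $I_i$ \emph{fresh} if it is disjoint from all $I_j$ with $j<i$. Form a gadget as follows:
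\begin{itemize}
\item for each non-local $e_i$, delete its side in the spine;
\item for each tooth between $e_{i-1}$ and $e_i$ such that $I_i$ is fresh, delete its side in $I_i$.
\end{itemize}
The deleted intervals are disjoint. A deleted position of the spine has its partner in some $I_i$. A deleted position of a fresh $I_i$ lies in no earlier interval and has its partner in $I_{i-1}$. So the replacement process terminates.

The cost is at most the number of fresh intervals, since each other $I_i$ can join the group of an earlier interval that it meets. For an $I_i$ that is not fresh, we give up at most one tooth, with $\lambda\le\ell$, but we also pay one unit of cost less. Therefore
\[
\sigma-c\ell\ge\sum_{e_i\text{ non-local}}\big(\lambda(e_i)-\ell\big)+\sum_{\text{teeth }e}\lambda(e).
\]

Each side of an edge lies in $d$ spines, and each corner of a vertex lies inside $d-1$ spines. The discarded spines account for $o(n)$ in the sum of the right-hand sides. Summing over spines, applying Lemma \ref{lem:compress} and dividing by $d$, we get
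\[
2\sum_e\lambda(e)+\Big(1-\frac1d\Big)\sum_{v\text{ good}}\lambda(v)\le2\ell(E-E_{\rm loc})+O(\eps n).
\]
Substituting \eqref{eq:good} and then \eqref{eq:total} gives
\[
2\kappa n-O(\eps n)\le2\ell(E+V').
\]
By Lemma \ref{lem:ribbon}(1),
\[
-\chi^-(\mathcal S)\ge-\chi(\mathcal S)\ge(1-O(\eps))\frac{\kappa n}{3\ell}=(1-O(\eps))\frac{\delta n}{3\log n}.
\]
Since this holds for every $\mathcal S$, Fact \ref{fact:scl} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\begin{proof}
Suppose first that $G$ has no nontrivial finite normal subgroup. Fix $\eta>0$ small in terms of $\eps$. Apply Propositions \ref{prop:upper} and \ref{prop:lower}, with parameter $\eta$, to the spheres of radius between $(1-\eta)n$ and $n$. The smaller spheres contain at most $Ce^{\delta(1-\eta)n}$ elements in all. So for some $K$ and all large $n$, the numerator in Theorem \ref{thm:main} is at most
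\[
\exp\big(\delta n-n/(\log n)^K\big).
\]

It remains to bound the denominator from below. The image of a ball in the abelianization has polynomial size. So, for a suitable constant $C_1$, some class of the abelianization contains at least $n^{-C}e^{\delta n/2}$ elements of $B(n/2-C_1)$. For $x,y$ in this class, the product $x*y^{-1}$ lies in one of four fixed classes. The multiplicity of $*$ is at most $Cn$. Multiplying by one of four fixed elements moves each product into $[G,G]$, and hence
\[
\#\big(B(n)\cap[G,G]\big)\ge n^{-C}e^{\delta n}
\]
for large $n$. This proves the theorem in this case.

In general, $G$ has a maximal finite normal subgroup \cite[Theorem 6.14]{DGO}. The quotient $\bar G$ is acylindrically hyperbolic and has no nontrivial finite normal subgroup. Give it the image of $S$ as generating set. Each ball of $G$ maps onto the corresponding ball of $\bar G$ with bounded fibres, so $\delta$ is unchanged.

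Homomorphisms to $\mathbb R$ and homogeneous quasimorphisms of $G$ descend to $\bar G$, so $\scl$ is unchanged as well. Finally, an element of $[\bar G,\bar G]$ of length at most $n-C$ has a lift in $B(n)\cap[G,G]$. Both estimates therefore pass from $\bar G$ to $G$.
\end{proof}

Corollaries \ref{cor:mod} and \ref{cor:hyp} follow, because the groups in question are acylindrically hyperbolic \cite{Osin}, and those of Corollary \ref{cor:mod} have finite abelianization.

\end{document}
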